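\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\rr{{\mathbb R}}\def\cc{{\mathbb C}}\def\zz{{\mathbb Z}}\def\nn{{\mathbb N}}\def\TT{{\mathbb T}}
\def\d{{\rm d}}\def\e{{\rm e}}\def\i{{\rm i}}\def\tr{{\rm tr}}\def\diam{{\rm diam}}
\def\cL{{\cal L}}\def\cO{{\cal O}}\def\cF{{\cal F}}\def\cD{{\cal D}}\def\cA{{\cal A}}\def\cX{{\cal X}}
\def\fh{{\mathfrak h}}\def\fe{{\mathfrak e}}
\def\one{{\bf 1}}
\def\eps{\varepsilon}

\begin{document}
\title{\bf Brownian motion of a quantum particle\\ on the surface of a Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.}
A particle hops on the boundary of a half-space filled with an ideal lattice Fermi gas at positive
temperature. All hopping is between nearest neighbours, the interaction is on-site, and the mass of
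the particle is arbitrary. For small but fixed coupling we prove that the measured positions of the
particle converge under diffusive scaling to Brownian motion. Its momentum relaxes to the equilibrium
distribution of the coupled system, a weak constant force produces a steady drift, and the Green--Kubo
formula and the Einstein relation hold exactly. Earlier Hamiltonian derivations of diffusion for all times
need either an independent reservoir with exponentially decaying correlations at each site, or a particle
with internal levels whose mass diverges as the coupling vanishes. The proof combines a Dyson expansion,
controlled by the $t^{-3/2}$ decay of the surface propagator, with a decoupling in time that preserves unitarity.
\end{quote}

\section{Introduction and motivation}

To derive Brownian motion from quantum mechanics, one would like to couple a particle by a short-range
force to an extended medium in thermal equilibrium, keep all parameters of the Hamiltonian fixed, and prove
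that the position of the particle is asymptotically a Wiener process. The obstacle is memory. The
excitations left by one collision travel through the medium and may meet the particle again, and the
correlations of the medium decay only like a power of time.

Most rigorous work removes this memory by a limit or by an assumption. A classical particle in an ideal gas
becomes Brownian when its mass diverges \cite{DGL}. An electron weakly coupled to phonons obeys a linear
Boltzmann equation on the kinetic time scale $\lambda^{-2}$, where $\lambda$ is the coupling constant
\cite{Er}. In a weak random potential, diffusion holds up to times $\lambda^{-2-\kappa}$ \cite{ESY}. A tracer
in a very dense Fermi gas moves freely \cite{JMPP}. Diffusion for all times is known if the medium is
replaced by Markovian noise \cite{KS,FS}. For a Hamiltonian quantum system at fixed coupling we know of two
settings in which diffusion has been proved for all times.
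\begin{enumerate}[(i)]
\item {\sl Independent reservoirs.} De Roeck, Fr\"ohlich and Pizzo \cite{DFP} attach a separate reservoir to
each lattice site and assume that its correlations decay exponentially in time. De Roeck, Fr\"ohlich and
Schnelli \cite{DFS} prove the Einstein relation in this setting. Excitations cannot travel from one site to
another there. Moreover, a lattice gas with finite-range hopping cannot serve as the reservoir, because its
correlations are Fourier transforms of compactly supported measures and so never decay exponentially.
\item {\sl Very heavy particles.} De Roeck and Fr\"ohlich \cite{DF} in dimension $d\ge4$, and De Roeck and
Kupiainen \cite{DK2} in dimension $d\ge3$, treat a single extended phonon field. Their particle has internal
levels and a mass of order $\lambda^{-2}$, so that it moves only a few lattice spacings per kinetic time.
\end{enumerate}

This leaves the problem of a structureless particle of fixed mass in a single extended medium. We solve it
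for a particle moving on the surface of the medium. The model is the simplest description of an atom
adsorbed on a metal: free fermions on $\zz^d\times\nn$, a particle on the boundary $\zz^d$, nearest-neighbour
hopping and an on-site interaction. The physical case is $d=2$. To our knowledge this is the first
derivation of Brownian motion and of the Einstein relation from a translation-invariant finite-range lattice
Hamiltonian with fixed parameters. A particle moving inside the medium is not covered; see
Section~\ref{sec:concl}.

We start from the idea used by Cornean, Moldoveanu and Pillet \cite{CMP}, following \cite{BM,FMU,JOP}, to
construct steady states of an interacting sample attached to semi-infinite leads. The propagator at the end
of a lead decays like $t^{-3/2}$. This is integrable, and it controls the Dyson expansion uniformly in time.
A half-space is a direct integral of such leads, one for each momentum parallel to the surface. The decay
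holds uniformly in that momentum, and so survives when the interaction is located at the position of a quantum
particle, however light.

One more step is needed, since summing the absolute values of all terms produces a factor $\e^{C\lambda^2t}$,
which no power law can compensate. We cut time into intervals of kinetic length, as in \cite{DFP,DK1}, and
remove the correlations between them one at a time by an interpolation of the kind used in constructive field
theory \cite{GJS,Br}. Each interpolated system is again Hamiltonian. All terms that we do not extract
explicitly therefore sum to a contraction. The outcome is an exact renewal equation whose kernel has a
finite first moment, and this turns out to be enough.

Section~\ref{sec:model} describes the model and Section~\ref{sec:results} states the theorems. They are proved
in Section~\ref{sec:proofs}. Section~\ref{sec:concl} lists what remains open.

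\section{The model}\label{sec:model}

Fix $d\ge1$, an inverse temperature $\beta\in(0,\infty)$, a chemical potential $\mu\in\rr$ and a hopping
amplitude $J>0$. Integrals over $\TT^d=(\rr/2\pi\zz)^d$ use normalized Haar measure, and
$\langle t\rangle=1+|t|$.

\subsection{The gas}

The one-particle space is $\fh=\ell^2(\zz^d\times\nn)$, with $\nn=\{0,1,\dots\}$, and the one-particle Hamiltonian
$h$ is minus the adjacency matrix. For $x\in\zz^d$ let $\delta_x\in\fh$ be the Kronecker delta at the boundary
site $(x,0)$. Separation of variables gives, for continuous $a$,
\begin{equation}\label{spec}
\langle\delta_x|a(h)\delta_{x'}\rangle=\int\d k\,\e^{\i k\cdot(x-x')}\int m(\d y)\,a(e(k)+y),
\qquad e(k)=-2\sum_{i=1}^d\cos k_i,
\end{equation}
where $m(\d y)=(2\pi)^{-1}\sqrt{4-y^2}\,\d y$ on $[-2,2]$.

The gas is in the gauge-invariant quasi-free state of density $\varrho(h)$, where
$\varrho(s)=(1+\e^{\beta(s-\mu)})^{-1}$. We work in its GNS representation, with cyclic vector $\Omega$. The free
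dynamics $\alpha^t(a(f))=a(\e^{\i th}f)$ is implemented by a self-adjoint operator $H_{\rm g}$ with
$H_{\rm g}\Omega=0$. Put $a_x=a(\delta_x)$ and
\[
g_>(k,z)=\int m(\d y)\,(1-\varrho(e(k)+y))\,\e^{-\i z(e(k)+y)},\qquad
g_<(k,z)=\int m(\d y)\,\varrho(e(k)+y)\,\e^{-\i z(e(k)+y)}.
\]
By \eqref{spec}, the expectations of $\alpha^z(a_x)a_{x'}^\ast$ and of $a_{x'}^\ast\alpha^z(a_x)$ are
$\int\e^{\i k\cdot(x-x')}g_>(k,z)\d k$ and $\int\e^{\i k\cdot(x-x')}g_<(k,z)\d k$, respectively.

\subsection{The coupled system}

The particle has Hilbert space $\ell^2(\zz^d)$, position $X$ and momentum $P\in\TT^d$, so that
$\e^{\i q\cdot X}f(P)\e^{-\i q\cdot X}=f(P-q)$. Its kinetic energy and velocity are
\[
E(p)=-2J\sum_{i=1}^d\cos p_i,\qquad v=\nabla E.
\]
We write $v_1$ also for the operator $v_1(P)$. Let $1_x$ be the projection onto the site $x$. In the presence of a
constant force $F\in\rr$ in the first direction, the Hamiltonian is
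\[
H_F=E(P)-FX_1+H_{\rm g}+\lambda V,\qquad
V=\sum_{x\in\zz^d}1_x\otimes\big(a_x^\ast a_x-(\Omega|a_x^\ast a_x\Omega)\big).
\]
The subtraction only shifts $H_F$ by a constant. Let $\tau_F^t(B)=\e^{\i tH_F}B\e^{-\i tH_F}$. For an operator $B$ of the
coupled system, $\langle B\rangle$ denotes its compression to $\ell^2(\zz^d)\otimes\Omega$, an operator on
$\ell^2(\zz^d)$. The reduced dynamics of the particle is
\[
Z_t(A)=\langle\tau_F^t(A)\rangle .
\]

Suppose that the particle starts in the density matrix $\rho$, the gas starts in equilibrium, and the position is measured at
times $0<T_1<\dots<T_N$. The probability of the outcomes $x_1,\dots,x_N$ is
\begin{equation}\label{meas}
\tr\Big(\rho\,\big\langle\tau_F^{T_1}(1_{x_1})\cdots\tau_F^{T_N}(1_{x_N})\cdots\tau_F^{T_1}(1_{x_1})\big\rangle\Big).
\end{equation}
The gas is not reset by the measurements.

\subsection{Thermal equilibrium}\label{sec:eq}

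The position of the particle has no equilibrium distribution, but translation-invariant observables do. Let $\cO$
be the $C^\ast$-algebra generated by the translations $S_y$ of the particle and by the operators
$\widehat A=\sum_x1_x\otimes A_x$. Here $A$ is a gauge-invariant element of the CAR algebra and $A_x$ is its translate by $x$.
This algebra is invariant under $\alpha$ and $\tau_F$, and it contains $K=E(P)+\lambda V$, which is entire analytic for $\alpha$.

Let $\omega_\ast$ be the vector state of the particle at the origin and the gas in $\Omega$. Then
$\omega_\ast(\widehat AS_y)=\delta_{y,0}(\Omega|A\Omega)$. Since the state of the gas is translation invariant,
$\omega_\ast$ is a $\beta$-KMS state on $\cO$ for $\alpha$. Define $\Gamma(u,u')$ by
$\partial_{u'}\Gamma(u,u')=-\Gamma(u,u')\alpha^{\i u'}(K)$ and $\Gamma(u,u)=1$. By Araki's perturbation theory
\cite[Section 5.4.1]{BR},
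\[
\omega(B)=\omega_\ast(B\,\Gamma(0,\beta))/\omega_\ast(\Gamma(0,\beta))
\]
is a $\beta$-KMS state on $\cO$ for $\tau_0$. It is the equilibrium state of the coupled system as seen from the particle.
For $0\le u\le\beta$,
\begin{equation}\label{imag}
\omega\big(B\,\tau_0^{\i u}(f(P))\big)
=\omega_\ast\big(B\,\Gamma(0,u)f(P)\Gamma(u,\beta)\big)/\omega_\ast(\Gamma(0,\beta)).
\end{equation}

\subsection{The kinetic generator}\label{sec:kin}

Fermi's golden rule assigns to a jump from $p$ to $p'$ the rate $\lambda^2w(p,p')$, where
\[
w(p,p')=\int_\rr S(p-p',t)\,\e^{\i t(E(p)-E(p'))}\d t,\qquad
S(q,t)=\int\d k\;g_>(k+q,t)\,\overline{g_<(k,t)}.
\]
Lemma~\ref{lem:decay} below gives $|S(q,t)|\le C\langle t\rangle^{-3}$, so $w$ is continuous. With
$\epsilon=e(k)+y$ and $\epsilon'=e(k+p-p')+y'$,
\[
w(p,p')=2\pi\int\d k\,m(\d y)\,m(\d y')\,\varrho(\epsilon)(1-\varrho(\epsilon'))\,
\delta\big(E(p)+\epsilon-E(p')-\epsilon'\big).
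\]
Hence $w\ge0$, $w(p,p)>0$, and $\e^{-\beta E(p)}w(p,p')$ is symmetric. On $\cX=L^\infty(\TT^d)$ put
\[
(\cL f)(p)=\int\d p'\,w(p,p')\big(f(p')-f(p)\big),\qquad
\pi(f)=\frac{\int f\e^{-\beta E}\d p}{\int\e^{-\beta E}\d p},\qquad \Pi f=\pi(f)\one,
\]
where $\one$ is the constant function. The rates are bounded below near the diagonal, so $\e^{\cL}$ dominates a positive
multiple of $\Pi$. By Doeblin's argument, $\e^{t\cL}\to\Pi$ exponentially fast in the operator norm of $\cX$.
As $-\cL$ is nonnegative and self-adjoint in $L^2(\pi)$, and $\pi(v_1)=0$, the kinetic diffusion constant
\[
D_0=\int_0^\infty\pi\big(v_1\e^{t\cL}v_1\big)\d t
\]
is finite and strictly positive.

\section{Results}\label{sec:results}

There is a constant $\lambda_0>0$, depending only on $d,J,\beta,\mu$, such that the three theorems of this section hold
whenever $0<|\lambda|<\lambda_0$.

\subsection{Brownian motion}

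\begin{theorem}\label{thm:bm}
Let $F=0$. There is a constant $D=D(\lambda)\in(0,\infty)$ with the following properties.
\begin{enumerate}[{\rm(1)}]
\item Let $\rho$ be any density matrix and let $0<t_1<\dots<t_N$. Let $x_1,\dots,x_N$ have the law \eqref{meas} with
$T_j=t_j/\eps^2$. As $\eps\downarrow0$, the vector $(\eps x_1,\dots,\eps x_N)$ converges in distribution to
$(\sqrt{2D}\,W_{t_1},\dots,\sqrt{2D}\,W_{t_N})$, where $W$ is standard Brownian motion in $\rr^d$.
\item If $\tr(\rho|X|^2)<\infty$, then
\[
\lim_{t\to\infty}\frac1t\,\tr\big(\rho\,Z_t(|X|^2)\big)=2dD.
\]
\item $\lambda^2D(\lambda)\to D_0$ as $\lambda\to0$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark 1.} The coupling is fixed in Parts (1) and (2). No relation between $J$ and the bandwidth of the gas is
assumed, so the particle may be faster or slower than the excitations it creates. Its mean free path is of order
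$\lambda^{-2}$, whereas it is of order one in \cite{DF,DK2}.

\subsection{Steady states}

\begin{theorem}\label{thm:ss}
There are $F_0=F_0(\lambda)>0$ and an integrable function $\fe$ on $[0,\infty)$, vanishing at infinity, such that the following
holds.
\begin{enumerate}[{\rm (1)}]
\item For $|F|\le F_0$ there is an absolutely continuous probability measure $\pi_F$ on $\TT^d$ with
\[
\|Z_t(f(P))-\pi_F(f)\|\le\fe(t)\|f\|_\infty\qquad(t\ge0,\ f\in\cX).
\]
In particular, $t^{-1}\langle\tau_F^t(X_1)-X_1\rangle$ converges in norm to the drift velocity $\bar v(F)=\pi_F(v_1)$.
\item The measure $\pi_0$ is the equilibrium distribution: $\pi_0(f)=\omega(f(P))$ for continuous $f$. It converges to $\pi$ in
total variation as $\lambda\to0$.
\end{enumerate}
\end{theorem}

\subsection{The Green--Kubo formula and the Einstein relation}

\begin{theorem}\label{thm:ein}
\begin{enumerate}[{\rm (1)}]
\item The velocity autocorrelation $c(t)=\omega(\tau_0^t(v_1)v_1)$ is integrable, and
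\[
D=\frac12\int_\rr c(t)\,\d t.
\]
\item The drift velocity satisfies $\bar v(0)=0$, is differentiable at $F=0$, and $\bar v'(0)=\beta D$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark 2.} The limit $t\to\infty$ is taken before $F\to0$. Part (2) is thus a statement about the true steady
state, and it shows that the mobility is finite and strictly positive.

\section{Proofs}\label{sec:proofs}

The letter $C$ denotes constants depending only on $d,J,\beta,\mu$, unless another dependence is indicated. Throughout, $|\lambda|$ is small.

\subsection{Preliminaries}

The first lemma contains the decay of a semi-infinite lead, as used in \cite{CMP}, and an extra gain for closed loops.

\begin{lemma}\label{lem:decay}
Let $n\ge2$, $g_j\in\{g_<,g_>\}$ and $|{\rm Im}\,z_j|\le\beta$ for $j=1,\dots,n$. Put $t_j={\rm Re}\,z_j$ and
$t_\ast=\max_j|t_j|$. Then $|g_j(k,z_j)|\le C\langle t_j\rangle^{-3/2}$, and
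\begin{equation}\label{loopdecay}
\int\d q_1\cdots\d q_n\,\Big|\int\d k\prod_{j=1}^ng_j(k+q_j,z_j)\Big|
\le C^n\langle t_\ast\rangle^{-1/2}\prod_{j=1}^n\langle t_j\rangle^{-3/2}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We use van der Corput's bound \cite[Chapter VIII]{St} in the form
\begin{equation}\label{vdc}
\Big|\int_I\e^{\i A\cos\theta}a(\theta)\,\d\theta\Big|\le C\langle A\rangle^{-1/2}\|a\|_{C^1}
\end{equation}
for intervals $I$ of length at most $2\pi$. Write $g_j(k,z_j)=\e^{-\i t_je(k)}u_j(k)$, where
\[
u_j(k)=\int m(\d y)\,\e^{-\i t_jy}a_j(e(k)+y)
\]
and $a_j$ is smooth, uniformly in $z_j$. The density of $m$ vanishes at $\pm2$.
Integrate by parts once in $y$, substitute $y=2\cos\theta$ and apply \eqref{vdc}. This gives
$|u_j|+|\nabla u_j|\le C\langle t_j\rangle^{-3/2}$.

As a function of the first component of $k$, the phase $\sum_jt_je(k+q_j)$ is a constant plus a shifted cosine of amplitude
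$A=2|\sum_jt_j\e^{\i q_{j,1}}|$. By \eqref{vdc}, the $k$-integral in \eqref{loopdecay} is at most
$C^n\langle A\rangle^{-1/2}\prod_j\langle t_j\rangle^{-3/2}$. Choose $j$ with $|t_j|=t_\ast$ and fix the other $q$'s. Then
$A\ge2t_\ast|\sin(q_{j,1}-\theta)|$ for some $\theta$. The integral of $\langle A\rangle^{-1/2}$ over $q_{j,1}$ is therefore at most
$C\langle t_\ast\rangle^{-1/2}$.\hfill$\square$

\bigskip
\noindent{\bf Twisted dynamics.} For $p\in\rr^d$ let $U_p(t,s)$ be the unitary propagator of
$E(P+p)-FX_1+\lambda\alpha^t(V)$, and let $U_p(t)=U_p(t,0)$. Then $U_p(t)=\e^{-\i p\cdot X}U_0(t)\e^{\i p\cdot X}$ and
\[
Z_t^p(A):=\langle U_p(t)^\ast A\,U_0(t)\rangle=\e^{-\i p\cdot X}Z_t(\e^{\i p\cdot X}A).
\]
We call $p$ the twist. By Duhamel's formula,
\begin{equation}\label{pder}
\|\partial_p^aU_p(t,s)\|\le C_a\langle t-s\rangle^{|a|}
\end{equation}
for every multi-index $a$. The map $Z_t^p$ commutes with lattice translations. It therefore acts as a contraction on the functions of
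$P$, which we identify with $\cX$.

\bigskip
\noindent{\bf Loops.} Expand $U_p(t)^\ast AU_0(t)$ in its norm convergent Dyson series. A vertex at time $s$ multiplies by
$\i\lambda\alpha^s(V)$ from the left ($\eta=+1$) or by $-\i\lambda\alpha^s(V)$ from the right ($\eta=-1$). Between vertices the
operator evolves by
\begin{equation}\label{free}
A\mapsto\e^{\i t(E(P+p)-FX_1)}A\,\e^{-\i t(E(P)-FX_1)} .
\end{equation}
The operators of the gas appear in the usual contour order \cite{FV,Ke}: first the left vertices by increasing time, then the right vertices by
decreasing time. By Wick's theorem their expectation is a sum over permutations without fixed points, because the mean density has
been subtracted in $V$. Each cycle carries a factor $-1$.

Insert the Fourier representation of each two-point function. The sum over the position $x$ of a vertex then produces a unitary
$\sum_x\e^{\i q\cdot x}1_x=\e^{\i q\cdot X}$, which we call a kick. Accordingly, a {\sl loop} is a sequence
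$\gamma=(s_j,\eta_j,q_j)_{j\in\zz/n\zz}$ with $n\ge2$, and its weight is the complex measure
\begin{equation}\label{nu}
\nu(\d\gamma)=-\frac1n\prod_j(\i\lambda\eta_j)
\Big[\int\d k\prod_jg_j(k+q_j,s_j-s_{j+1})\Big]\prod_j\d s_j\,\d q_j .
\end{equation}
Here $g_j=g_>$ if vertex $j$ precedes vertex $j+1$ in contour order, and $g_j=-g_<$ otherwise. The pairs $(j,j+1)$ are the
{\sl lines} of the loop. The momentum of line $j$ has been written as $k+q_j$, with a redundant integration over $k$. Vertex $j$ multiplies
by the kick $\e^{\i(q_j-q_{j-1})\cdot X}$ on the side $\eta_j$.

Let $\cF(\gamma_1,\dots,\gamma_N)$ be the evolution \eqref{free} over $[0,t]$, interrupted by the kicks of the given loops. It is a
contraction. It preserves $\cX$, since the momenta of the kicks of each loop add up to zero. Collecting the cycles gives
\begin{equation}\label{loopexp}
Z_t^p=\sum_{N\ge0}\frac1{N!}\int\nu(\d\gamma_1)\cdots\nu(\d\gamma_N)\,\cF(\gamma_1,\dots,\gamma_N),
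\end{equation}
where all times lie in $[0,t]$. The next lemma shows that this series converges absolutely, which justifies the rearrangement.

By \eqref{loopdecay}, after summation over the $\eta_j$ and integration over the $q_j$, the measure $|\nu|$ is dominated by
\[
\bar\nu=\frac1n(C|\lambda|)^n\langle t_\ast\rangle^{-1/2}\prod_j\langle t_j\rangle^{-3/2}\d s_j,
\qquad t_j=s_j-s_{j+1}.
\]
We regard $\bar\nu$ as a translation-invariant measure on loops with times in $\rr$. Let $\diam\,\gamma=\max_js_j-\min_js_j$.
Let $b(s)$ be the $\bar\nu$-measure of the loops with $\diam\,\gamma>s$ whose latest time lies in $[0,1]$.

\begin{lemma}\label{lem:b}
The function $b$ is nonincreasing, and
\[
b(0)+\int_0^\infty(1+s)\,b(s)\,\d s\le C\lambda^2 .
\]
The loops with $n\ge3$ contribute at most $C|\lambda|^3$ to $b(0)$.
\end{lemma}

\noindent{\bf Proof.} It suffices to integrate $(1+\diam\,\gamma)^2$ over the loops whose latest time lies in $[0,1]$. There are
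$n^2$ ways to choose the latest vertex and a longest line. As integration variables take the latest time and the $t_j$ of the other
$n-1$ lines. Since $\diam\,\gamma\le nt_\ast$, we have $(1+\diam\,\gamma)^2\langle t_\ast\rangle^{-1/2-3/2}\le n^2$. Each of the
remaining factors $\langle t_j\rangle^{-3/2}$ is integrable. The loops with $n$ vertices thus contribute at most
$n^3(C|\lambda|)^n$.\hfill$\square$

\subsection{Decoupling in time}

Fix $\ell\ge1$. A {\sl schedule} consists of times $0=s_0<s_1<\dots<s_n$ with $\ell\le s_i-s_{i-1}\le2\ell$, together with a twist for each block
$[s_{i-1},s_i]$. At the beginning of any block we also allow the insertion of the measurement map
\[
\cD(B)=\sum_x1_xB1_x .
\]
This is a unital contraction that commutes with translations. Let $Z_{[i,j]}$ be the contraction of $\cX$ obtained by running the blocks
$i,\dots,j$, starting from the equilibrium gas, and then applying $\langle\,\cdot\,\rangle$. It is the identity if $i>j$.
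Formula \eqref{loopexp} holds for $Z_{[i,j]}$, with the twists and the maps $\cD$ included in $\cF$.

\begin{lemma}\label{lem:renewal}
There are operators $K_{[i,j]}$ on $\cX$, depending only on the blocks $i,\dots,j$, such that $K_{[i,i]}=Z_{[i,i]}$ and
\begin{equation}\label{renewal}
Z_{[i,n]}=\sum_{j=i}^nK_{[i,j]}\,Z_{[j+1,n]} .
\end{equation}
There is also a sequence $(k_m)_{m\ge1}$, depending on $\lambda$ and $\ell$ but not on the schedule or on $F$, with
$\sum_m(1+m)k_m\le C\lambda^2$. For $m=j-i\ge1$ the following bounds hold.
\begin{enumerate}[{\rm(1)}]
\item $\|K_{[i,j]}\|\le k_m$.
\item $\|K_{[i,j]}\one\|\le C\ell|p|\,k_m$, where $p$ is the twist of block $j$.
\item If all blocks have the same twist $p$, then $K(p)=K_{[i,j]}$ is smooth in $p$, and
\[
\|K(p)-K(0)\|\le C\ell|p|\,mk_m,\qquad
\|K(p)\one-p\cdot\nabla K(0)\one\|\le C\ell^2|p|^2\,mk_m .
\]
\end{enumerate}
\end{lemma}

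\noindent{\bf Proof.} We may take $i=1$.

{\sl Step 1: interpolation.} For $\sigma\in[0,1]^{n-1}$ put
\[
\nu_\sigma(\d\gamma)=\nu(\d\gamma)\prod_c\sigma_c^{\,n_c(\gamma)},
\]
where $n_c(\gamma)$ is the number of lines of $\gamma$ that cross the time $s_c$. For a finite family $\cal G$ of loops, called marked,
define
\[
Z_\sigma[{\cal G}]=\sum_{N\ge0}\frac1{N!}\int\nu_\sigma(\d\gamma_1)\cdots\nu_\sigma(\d\gamma_N)\,
\cF({\cal G},\gamma_1,\dots,\gamma_N).
\]
The essential point is that
\begin{equation}\label{contr}
\|Z_\sigma[{\cal G}]\|\le1 .
\end{equation}
To prove this, let $\zeta'_1,\dots,\zeta'_n$ be an orthonormal basis of $\cc^n$. Put $\zeta_1=\zeta'_1$ and
$\zeta_{c+1}=\sigma_c\zeta_c+(1-\sigma_c^2)^{1/2}\zeta'_{c+1}$. These are unit vectors with
$\langle\zeta_a|\zeta_{a'}\rangle=\sigma_a\cdots\sigma_{a'-1}$ for $a<a'$. Consider the Fermi gas over $\fh\otimes\cc^n$ with
Hamiltonian $h\otimes1$ and density $\varrho(h)\otimes1$. During block $a$, couple the particle to it by replacing $a_x$ with
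$a(\delta_x\otimes\zeta_a)$ in $V$. A line between blocks $a$ and $a'$ then acquires the factor $\langle\zeta_a|\zeta_{a'}\rangle$, so the
loop weight of this system is $\nu_\sigma$. Hence $Z_\sigma[{\cal G}]$ is the reduced dynamics of this system, with the kicks of $\cal G$
inserted. It is a composition of multiplications by unitaries, of maps $\cD$, and of $\langle\,\cdot\,\rangle$. This proves \eqref{contr}.

{\sl Step 2: expansion.} Differentiating the absolutely convergent series gives
\begin{equation}\label{ftc}
Z_\sigma[{\cal G}]\big|_{\sigma_c=1}=Z_\sigma[{\cal G}]\big|_{\sigma_c=0}
+\int_0^1\d\sigma_c\int(\partial_{\sigma_c}\nu_\sigma)(\d\gamma)\,Z_\sigma[{\cal G},\gamma].
\end{equation}
The new marked loop $\gamma$ crosses $s_c$. If $\sigma_c=0$, no unmarked loop crosses $s_c$. If in addition all marked loops lie before
$s_c$, the series factorizes into its part on the blocks $1,\dots,c$ and its part on the blocks $c+1,\dots,n$.

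Start with all $\sigma_c=1$ and apply \eqref{ftc} at $c_1=1$. In the integral term, let $c_2>c_1$ be the block containing the latest
vertex of the marked loop $\gamma_1$. If $c_2=n$, stop. Otherwise apply \eqref{ftc} at $c_2$ to $Z_\sigma[\gamma_1]$. The weight of $\gamma_1$
does not involve $\sigma_{c_2}$. Continue in this way, always interpolating at the end of the last block reached by a marked loop.
The process terminates and gives \eqref{renewal}, where for $j>1$
\begin{equation}\label{K}
K_{[1,j]}=\sum_{r\ge1}\ \sum_{1=c_1<\dots<c_{r+1}=j}\int_{[0,1]^r}\prod_{a=1}^r\d\sigma_{c_a}
\int\prod_{a=1}^r(\partial_{\sigma_{c_a}}\nu_\sigma)(\d\gamma_a)\;Z_\sigma[\gamma_1,\dots,\gamma_r].
\end{equation}
In this formula only the blocks $1,\dots,j$ are present, the remaining $\sigma_c$ equal $1$, and the latest vertex of $\gamma_a$ lies in block
$c_{a+1}$.

{\sl Step 3: Part {\rm(1)}.} In the weight of $\gamma_a$, bound the undifferentiated factors $\sigma_c$ by $1$. The differentiated one integrates to
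$1$ if $\gamma_a$ crosses $s_{c_a}$, and vanishes otherwise. The $\bar\nu$-measure of the loops that cross a given $s_c$ and end in block $c+m$ is at most
$b_m$, where
\[
b_1=\int_0^\infty b(s)\,\d s,\qquad b_m=2\ell\,b((m-1)\ell)\quad(m\ge2).
\]
Since $b$ is nonincreasing and $\ell\ge1$, Lemma~\ref{lem:b} gives $\sum_mmb_m\le C\lambda^2$. Let $(k_m)$ be the sum of the convolution powers of order
$r\ge1$ of $(b_m)$. Then $\sum_m(1+m)k_m\le C\lambda^2$, and Part (1) follows from \eqref{contr} and \eqref{K}.

{\sl Step 4: Parts {\rm(2)} and {\rm(3)}.} In \eqref{K} the twist enters only through the left propagators of the system of Step 1. These obey
\eqref{pder}, and the total time is at most $2(m+1)\ell$. This gives smoothness and the first bound of Part (3).

Now apply \eqref{K} to $\one$. The latest marked vertex belongs to $\gamma_r$ and sits at a time $s$ in block $j$. Changing its side does not change
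its contour order relative to any other vertex of $\gamma_r$. By \eqref{nu}, it therefore only reverses the sign of the weight. The sum over the two sides
replaces $Z_\sigma[\gamma_1,\dots,\gamma_r]\one$ by
\[
\Phi_p\big([\e^{\i q\cdot X},\,Y_p-1]\big),\qquad Y_p=U_p(s_j,s)^\ast U_0(s_j,s).
\]
Here $\e^{\i q\cdot X}$ is the kick of that vertex, the propagators are those of the system of Step 1, and $\Phi_p$ is the contraction describing
the evolution before time $s$. Since $s_j-s\le2\ell$, the bound \eqref{pder} gives
\[
\|Y_p-1\|\le C\ell|p|,\qquad\|Y_p-1-p\cdot\nabla Y_0\|\le C\ell^2|p|^2 .
\]
For a common twist it also gives $\|\Phi_p-\Phi_0\|\le Cm\ell|p|$. Summing as in Step 3 proves the two remaining bounds.\hfill$\square$

\bigskip
We need the same expansion when the coupled system starts in equilibrium.

\begin{lemma}\label{lem:eq}
Let $B\in\{1,v_1\}$ and $0\le u\le\beta$, and put
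\[
\Lambda_t^p(f)=\omega\big(U_p(t)^\ast f(P)U_0(t)\,\tau_0^{\i u}(B)\big).
\]
For a schedule with $s_n=t$, common twist $p$ and no measurements,
\begin{equation}\label{eqrenewal}
\Lambda_t^p=\sum_{j=0}^n\Lambda_{[0,j]}\,Z_{[j+1,n]},\qquad
\Lambda_{[0,0]}(f)=\omega\big(f(P)\tau_0^{\i u}(B)\big).
\end{equation}
For $j\ge1$ the functionals $\Lambda_{[0,j]}$ obey the bounds of Lemma~\ref{lem:renewal} with $m=j$, up to a constant factor independent of $u$ and $F$.
\end{lemma}

\noindent{\bf Proof.} Use \eqref{imag}, which also defines $\Lambda_t^p$ on all of $\cX$, and expand the two factors $\Gamma$ in powers of $\lambda$.
This adds vertices with factor $-\lambda$ at imaginary times $\i u'$, where $0\le u'\le\beta$. They come last in contour order, by increasing $u'$.
Label such a vertex by $s=-u'$, and regard $[-\beta,0]$ as block number $0$.

The time argument of every line has imaginary part at most $\beta$ in modulus. Its real part differs from the difference of the labels by at most
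$\beta$. By Lemma~\ref{lem:decay}, the loop weights are dominated by $\bar\nu$, after an increase of its constant $C$ that we may assume made from the start.
The maps $\cF$ now contain factors $\e^{-u''E(P)}$ of total length $\beta$, as well as $B$, and are bounded by a constant.

Step 1 above applies with one more vector $\zeta_0$. The imaginary-time evolution with kicks inserted is bounded by
$\exp(\beta\sup_{0\le u'\le\beta}\|\alpha^{\i u'}(K)\|)\le C$, uniformly in $\sigma$. So \eqref{contr} holds with a constant in place of $1$.
Also $\omega_\ast(\Gamma(0,\beta))\ge1/C$, by continuity at $\lambda=0$. Steps 2--4 are unchanged, starting from the time $s_0=0$.
For $j\ge1$ the latest marked vertex lies at a real time, as Step 4 requires.\hfill$\square$

\subsection{One kinetic time}

The following is a weak coupling limit in the sense of Davies \cite{Da}. For $\kappa\in\rr^d$ put $\cL_\kappa=\cL+\i\kappa\cdot v$.

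\begin{lemma}\label{lem:kin}
Let $F=0$, fix $L>0$ and put $\ell=L\lambda^{-2}$. As $\lambda\to0$, the operator $Z_\ell^{\lambda^2\kappa}$ converges to $\e^{L\cL_\kappa}$ in the
operator norm of $\cX$. The first and second derivatives with respect to $\kappa$ converge as well.
\end{lemma}

\noindent{\bf Proof.} By Lemma~\ref{lem:b}, the loops in $[0,\ell]$ have total mass at most $CL$, and those with $n\ge3$ have mass at most
$CL|\lambda|$. The pairs of loops whose time spans intersect have mass at most $C\ell\lambda^4=CL\lambda^2$. Up to an error of at most
$C\e^{CL}L|\lambda|$, we may thus restrict \eqref{loopexp} to loops with two vertices and disjoint spans.

Such a term is a time-ordered product of two kinds of factors. A gap of length $\lambda^{-2}T$ between loops gives multiplication by
$\exp(\i\lambda^{-2}T(E(\cdot+\lambda^2\kappa)-E))$. This converges uniformly to $\e^{\i T\kappa\cdot v}$. A loop of duration $t$, summed over sides and
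integrated over momenta, gives an operator $\lambda^2M_p(t)$, where $p=\lambda^2\kappa$. It satisfies $\|M_p(t)\|\le C\langle t\rangle^{-3}$, and $M_p(t)\to M_0(t)$ in norm as
$p\to0$.

With $V_t$ the uncoupled evolution of $V$, we have $M_0(t)f=-\langle[V,[V_t,f(P)]]\rangle$. Moreover,
\[
\langle V_tf(P)V\rangle=\int\d q\,S(q,t)\,\e^{\i t(E(P)-E(P-q))}f(P-q).
\]
Exchanging $V_t$ and $V$ replaces $t$ by $-t$. The other two terms of the double commutator are obtained by taking $f=\one$ and multiplying by $f(P)$.
Hence $\int_0^\infty M_0(t)\,\d t=\cL$.

Rescale the starting times of the loops by $\lambda^2$. By dominated convergence, the term with $N$ loops tends to the term of order $N$ in the
expansion of $\e^{L(\i\kappa\cdot v+\cL)}$ in powers of $\cL$. It is bounded by $(CL)^N/N!$, so the sums converge too.
Finally, by \eqref{pder} the third derivatives in $\kappa$ are bounded uniformly in $\lambda$. This implies convergence of the lower
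derivatives.\hfill$\square$

\bigskip
We now fix the constants. Choose $L\ge1$ with $\|\e^{L\cL}-\Pi\|\le1/8$, and let $\ell=L\lambda^{-2}$ from now on. Choose $\lambda_0$ so small that
$\sum_mk_m\le1/8$ and, for $F=0$, $\|Z_\ell^0-\Pi\|\le1/4$. We claim that
\begin{equation}\label{doeblin}
\|Z_\ell^p-\Pi\|\le3/8
\end{equation}
if $F=0$ and $|p|$ is small, and also if $p=0$ and $|F|\le F_0(\lambda)$ for some $F_0(\lambda)>0$.

The first case follows from \eqref{pder}. For the second, let $e_1$ be the first unit vector and write
\begin{equation}\label{gauge}
U_0(t)=\e^{\i FtX_1}\widetilde U(t),
\end{equation}
where $\widetilde U$ is the propagator of $E(P+Fte_1)+\lambda\alpha^t(V)$. It differs from the propagator without force by at most
$C|F|t^2$. So $Z_\ell^0$ is within $C|F|\ell^2$ of the force-free map composed with the shift $f\mapsto f(\cdot+F\ell e_1)$. As $\pi$ has a smooth density,
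composition with this shift changes $\Pi$ by at most $C|F|\ell$. This proves the claim.

\subsection{The renewal equation}\label{sec:ren}

Take blocks of length $\ell$ with a common twist $p$ and no measurements, in either case of \eqref{doeblin}. Put $K_m(p)=K_{[1,m]}$. Let $\cA$ denote the
power series in $z$ with absolutely summable coefficients, whether these are numbers, elements of $\cX$ or operators on $\cX$. Define
\[
R(z,p)=\sum_{m\ge1}z^mK_m(p)-z\Pi,\qquad G=(1-R)^{-1}.
\]
The coefficients of $R$ satisfy $\|R_1\|\le3/8$ and $\|R_m\|\le k_{m-1}$ for $m\ge2$. Thus $\|R\|_\cA\le1/2$ and $G\in\cA$. Moreover,
$\|G_m\|\le\bar g_m$ for a sequence independent of $p$ and $F$ with $\sum_m(1+m)\bar g_m<\infty$. Put
\[
y=R\one,\qquad r=G\one=\one+Gy,\qquad\chi=\pi(r)-1=\pi(Gy).
\]
By \eqref{renewal}, $\sum_nz^nZ^p_{n\ell}=(1-R-z\Pi)^{-1}$ as formal power series. Since $\Pi$ has rank one,
\begin{equation}\label{rankone}
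\sum_{n\ge0}z^nZ^p_{n\ell}f=Gf+\frac{z\,\pi(Gf)}{1-z-z\chi}\,r,\qquad
\sum_{n\ge0}z^nZ^p_{n\ell}\one=\frac{r}{1-z-z\chi}.
\end{equation}
At $p=0$ we have $K_1\one=\one$, and $K_m\one=0$ for $m\ge2$ by Lemma~\ref{lem:renewal}(2). So $y=0$, $r=\one$ and $\chi=0$ there.

Let $F=0$. By Lemma~\ref{lem:renewal}(3) and dominated convergence, $R$ is differentiable at $p=0$ in $\cA$, and $y$ has a second order Taylor
expansion in $\cA$ with remainder $o(|p|^2)$. Because $y$ vanishes at $p=0$, the product $Gy$ has such an expansion too, and hence so do $r$ and $\chi$.
The maps $Z^p_{n\ell}$, and therefore the $K_m(p)$, are covariant under signed permutations of the coordinates, and $\pi$ is invariant. It follows that
\begin{equation}\label{chi}
\chi(z,p)=-\ell|p|^2\vartheta(z)+o(|p|^2)\quad\text{in }\cA,
\end{equation}
for a scalar series $\vartheta\in\cA$. We define
\[
D=\vartheta(1).
\]

Expanding the second formula of \eqref{rankone} gives, for each $n$,
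\begin{equation}\label{taylor}
Z^{se_1}_{n\ell}\one=\one+s\,\phi_n+s^2\psi_n+o(s^2),\qquad
\sup_n\|\phi_n\|<\infty,\qquad\|\psi_n+n\ell D\one\|=o(n).
\end{equation}
Indeed, the Taylor coefficients of $r$ belong to $\cA$ and contribute partial sums of summable sequences. The only other term is the coefficient of $z^n$ in
$-\ell z\vartheta(z)(1-z)^{-2}$, which is $-n\ell\vartheta(1)+o(n)$.

We also have, in the norm of $\cX$,
\begin{equation}\label{clt}
Z_{n\ell}^{\eps\xi}\one\to\e^{-D|\xi|^2t}\one\qquad\text{if }\eps\to0\text{ and }n\ell\eps^2\to t.
\end{equation}
To see this, let $A_n$ be the coefficients of $(1-z-z\chi(z,\eps\xi))^{-1}$. Then $A_0=1$ and
\[
A_{n+1}-A_n=\sum_{m=0}^n\chi_m(\eps\xi)A_{n-m}.
\]
By \eqref{chi}, $\|\chi\|_\cA=O(\eps^2)$. So for bounded $n\eps^2$ the $A_n$ are bounded and their increments are $O(\eps^2)$. The piecewise linear
functions with value $A_n$ at $n\ell\eps^2$ are therefore equicontinuous on compact intervals. By \eqref{chi} and the summability of $\vartheta$, every limit point satisfies
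$A(t)=1-D|\xi|^2\int_0^tA(s)\,\d s$. Hence $A_n\to\e^{-D|\xi|^2t}$. Since $r\to\one$ in $\cA$, \eqref{rankone} gives \eqref{clt}.

The limit in \eqref{clt} is a limit of characteristic functions, so it is conjugated under $\xi\mapsto-\xi$. Hence $D$ is real.

\subsection{Proof of Theorem \ref{thm:bm}}

\noindent{\bf Part (1).} Put $x_0=0$ and $T_0=t_0=0$. By \eqref{meas}, and since $\cD$ commutes with left multiplication by $\e^{\i p\cdot X}$,
\[
{\mathbb E}\exp\Big(\i\eps\sum_{j=1}^N\xi_j\cdot(x_j-x_{j-1})\Big)=\tr\big(\rho\,\e^{\i\eps\xi_1\cdot X}\Psi_N(P)\big).
\]
Here $\Psi_N\in\cX$ is the reduced evolution of $\one$ over $[0,T_N]$, with twist $\eps\xi_j$ on $[T_{j-1},T_j]$ and with $\cD$ inserted at
$T_1,\dots,T_{N-1}$. We have $\tr(\rho\,\e^{\i\eps\xi_1\cdot X})\to1$. By L\'evy's theorem, it suffices to prove that
\begin{equation}\label{induct}
\big\|\Psi_N-\e^{-D|\xi_N|^2(t_N-t_{N-1})}\Psi_{N-1}\big\|\to0,\qquad\Psi_0=\one,
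\end{equation}
and then use induction on $N$.

Divide each $[T_{j-1},T_j]$ into a first block of length in $[\ell,2\ell)$, followed by blocks of length $\ell$. Let $a$ be the first block of the last
interval. Iterating \eqref{renewal} writes $Z_{[1,n]}$ as a sum of products of $K$'s over all partitions of $\{1,\dots,n\}$ into intervals. Sort the terms by the
interval containing $a$:
\[
\Psi_N=\sum_{i\le a\le j}Z_{[1,i-1]}\,K_{[i,j]}\,Z_{[j+1,n]}\one .
\]
The terms with $j-i\ge M$ contribute at most $\sum_{m\ge M}(m+1)k_m$, which is small for large $M$, uniformly in $\eps$.

If $j-i<M$, then \eqref{clt} shows that $Z_{[j+1,n]}\one$ converges to $\e^{-D|\xi_N|^2(t_N-t_{N-1})}\one$. For $i<j$ we have $K_{[i,j]}\one\to0$, by
Lemma~\ref{lem:renewal}(2). For $i=j=a$ we have $K_{[a,a]}\one\to\one$, by \eqref{pder}. Since $Z_{[1,a-1]}\one=\Psi_{N-1}$, this proves \eqref{induct}.

\bigskip
\noindent{\bf Part (2).} The displacement $\Delta_t=\tau_0^t(X_1)-X_1=\int_0^t\tau_0^s(v_1)\,\d s$ is bounded. At $s=0$ we have
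$\partial_sU_{se_1}(t)=-\i U_0(t)\Delta_t$. Therefore
\begin{equation}\label{msd}
2-2\,{\rm Re}\big(U_{se_1}(t)^\ast U_0(t)\big)=\big|U_{se_1}(t)-U_0(t)\big|^2=s^2\Delta_t^2+O(s^3).
\end{equation}
Together with \eqref{taylor}, this gives $\|\langle\Delta_{n\ell}^2\rangle-2Dn\ell\|=o(n)$. Since $\|\Delta_t-\Delta_{t'}\|\le2J|t-t'|$, we get
$\|\langle\Delta_t^2\rangle-2Dt\|=o(t)$ for all $t$. The same holds in each coordinate direction. The Cauchy--Schwarz inequality and
$\tr(\rho|X|^2)<\infty$ complete the proof.

\bigskip
\noindent{\bf Part (3).} Put $p=\lambda^2\kappa$. By \eqref{chi}, the quadratic term in $\kappa$ of
\[
\chi(1,p)=\pi\big((1-R(1,p))^{-1}y(1,p)\big)
\]
is $-L\lambda^2D|\kappa|^2$. This term is a continuous function of $R(1,\cdot)$, its first $\kappa$-derivatives, and the first two $\kappa$-derivatives of
$y(1,\cdot)$, all taken at $\kappa=0$. Since $\ell|p|=L|\kappa|$, Lemma~\ref{lem:renewal} shows that the $K_m$ with $m\ge2$ contribute $O(\lambda^2)$ to these
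quantities. The contribution of $K_1$ converges by Lemma~\ref{lem:kin}.

The limit of the quadratic term is thus obtained by taking $K_1=\e^{L\cL_\kappa}$ and $K_m=0$ for $m\ge2$. The derivation of \eqref{taylor} applies to this
kernel as well. For $\kappa=se_1$, it identifies the limit of $-L\lambda^2D$ with the growth rate in $n$ of the coefficient of $s^2$ in $\e^{nL\cL_\kappa}\one$.
That coefficient is
\[
-\int_0^{nL}\d t\int_0^t\d t'\;\e^{t'\cL}\big(v_1\e^{(t-t')\cL}v_1\big)=-nLD_0\one+O(1).
\]
Hence $\lambda^2D\to D_0$. Decreasing $\lambda_0$ if necessary, we have $D>0$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:ss}}

\noindent{\bf Part (1).} Let $p=0$ and $|F|\le F_0$. Then $r=\one$ and $\chi=0$ in \eqref{rankone}, so
\[
Z_{n\ell}=G_n+\sum_{j<n}\Pi G_j .
\]
Put $\pi_F(f)=\pi(G(1)f)$ and $\Pi_Ff=\pi_F(f)\one$. Then
\[
\|Z_{n\ell}-\Pi_F\|\le e_n:=\bar g_n+\sum_{j\ge n}\bar g_j .
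\]
The sequence $(e_n)$ is summable because $(\bar g_j)$ has a finite first moment.

For $t\in[n\ell,(n+1)\ell)$ with $n\ge1$, use a schedule with $n$ blocks, all of length $\ell$ except the first. Since $\sum_jK_{[1,j]}\one=\one$,
\eqref{renewal} gives
\[
Z_t-\Pi_F=\sum_{j=1}^nK_{[1,j]}\big(Z_{(n-j)\ell}-\Pi_F\big).
\]
With $k_0=1$, the norm of the right side is at most $\sum_jk_{j-1}e_{n-j}$. This is summable in $n$ and independent of $F$. It defines $\fe$ on $[\ell,\infty)$,
and we put $\fe=2$ on $[0,\ell)$.

The functional $\pi_F$ is the norm limit of the absolutely continuous probability measures $f\mapsto\tr(\rho Z_tf)$, so it is one itself. The statement on the drift
follows from $\tau_F^t(X_1)-X_1=\int_0^t\tau_F^s(v_1)\,\d s$.

\bigskip
\noindent{\bf Part (2).} Use Lemma~\ref{lem:eq} with $p=0$ and the schedule just described. We have $\Lambda_{[0,0]}(\one)=\omega(B)$ and
$\Lambda_{[0,j]}(\one)=0$ for $j\ge1$. Therefore
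\[
\Lambda_t^0(f)-\omega(B)\pi_F(f)=\sum_{j=0}^n\Lambda_{[0,j]}\big((Z_{[j+1,n]}-\Pi_F)f\big).
\]
The term $j=0$ is at most $C\fe(t)\|f\|_\infty$, and the others are at most $Ck_je_{n-j}\|f\|_\infty$. So there is an integrable function $\fe'$,
vanishing at infinity, such that
\begin{equation}\label{mix}
\big|\omega\big(\tau_F^t(f(P))\,\tau_0^{\i u}(B)\big)-\omega(B)\,\pi_F(f)\big|\le\fe'(t)\|f\|_\infty
\end{equation}
for all $t\ge0$, $|F|\le F_0$, $0\le u\le\beta$ and $B\in\{1,v_1\}$.

Take $F=0$ and $B=1$. The invariance of $\omega$ under $\tau_0$ gives $\pi_0(f)=\omega(f(P))$. As $\lambda\to0$, Lemma~\ref{lem:kin} and $\sum_mk_m=O(\lambda^2)$ show that
$R(1,0)\to\e^{L\cL}-\Pi$ in norm. Since $\pi\circ(\e^{L\cL}-\Pi)=0$, we conclude that $\pi_0=\pi\circ G(1)\to\pi$ in norm.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:ein}}

By reflection symmetry, $\omega(v_1)=0$. Put
\[
c_F(t,u)=\omega\big(\tau_F^t(v_1)\,\tau_0^{\i u}(v_1)\big).
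\]
Then \eqref{mix} gives
\begin{equation}\label{cF}
|c_F(t,u)|\le2J\,\fe'(t)\qquad(t\ge0,\ |F|\le F_0,\ 0\le u\le\beta).
\end{equation}

\noindent{\bf Part (1).} We have $c(t)=c_0(t,0)$ and $c(-t)=\overline{c(t)}$, so $c$ is integrable. Hence
\[
\omega(\Delta_t^2)=\int_0^t\!\!\int_0^tc(s-s')\,\d s\,\d s'=t\int_\rr c(s)\,\d s+o(t).
\]
On the other hand, take $B=1$, $F=0$, $t=n\ell$ and $p=se_1$ in \eqref{eqrenewal}, and insert \eqref{taylor}. The coefficient of $s^2$ in
$\Lambda_t^p(\one)$ is the sum over $j$ of three terms:
\[
\Lambda_{[0,j]}\big|_{s=0}(\psi_{n-j}),\qquad
\partial_s\Lambda_{[0,j]}\big|_{s=0}(\phi_{n-j}),\qquad
\tfrac12\,\partial_s^2\Lambda_{[0,j]}(\one)\big|_{s=0}.
\]
The last two vanish for $j=0$. By Lemma~\ref{lem:eq} they are $O(jk_j)$ for $j\ge1$, so their sum is bounded in $n$.
In the first, $\psi_{n-j}=-(n-j)\ell D\one+o(n)$ uniformly in $j$, and $\Lambda_{[0,j]}(\one)=\delta_{j,0}$ at $s=0$. These terms therefore sum to
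$-n\ell D+o(n)$. By \eqref{msd}, $\omega(\Delta_{n\ell}^2)=2Dn\ell+o(n)$. Comparing the two expressions proves Part (1).

\bigskip
\noindent{\bf Part (2).} The automorphisms $\theta_s(B)=\e^{\i sX_1}B\e^{-\i sX_1}$ of $\cO$ leave $\omega_\ast$ invariant and commute with $\alpha$.
Let $\delta$ be their generator. Then $\delta(K)=-v_1$, so
\[
\delta(\Gamma(0,\beta))=\int_0^\beta\Gamma(0,u)\,v_1\,\Gamma(u,\beta)\,\d u .
\]
Apply $\omega_\ast\circ\delta=0$ to $B\,\Gamma(0,\beta)$ and use \eqref{imag}. For $B$ in the domain of $\delta$ this gives
\begin{equation}\label{kubo}
\omega(\delta(B))=-\int_0^\beta\omega\big(B\,\tau_0^{\i u}(v_1)\big)\,\d u .
\end{equation}

The operator $B=\tau_F^t(v_1)$ lies in this domain, since $\theta_s$ only replaces $P$ by $P-se_1$ in $E$ and in $v_1$. By \eqref{gauge},
$\tau_F^{t'}(B)=\tau_0^{t'}(\theta_{-Ft'}(B))+O(t'^2)$ as $t'\to0$. The $\tau_0$-invariance of $\omega$ and \eqref{kubo} now yield
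\[
\frac{\d}{\d t}\,\omega(\tau_F^t(v_1))=-F\,\omega\big(\delta(\tau_F^t(v_1))\big)=F\int_0^\beta c_F(t,u)\,\d u .
\]
The function $\omega(\tau_F^t(v_1))$ vanishes at $t=0$. By \eqref{mix} with $B=1$, it tends to $\bar v(F)$. Hence
\[
\bar v(F)=F\int_0^\infty\d t\int_0^\beta\d u\;c_F(t,u).
\]
By \eqref{gauge}, $c_F(t,u)\to c_0(t,u)$ as $F\to0$. By \eqref{cF} and dominated convergence, $\bar v$ is differentiable at $0$, with
\[
\bar v'(0)=\int_0^\infty\d t\int_0^\beta\d u\;c_0(t,u).
\]

The element $v_1$ is entire analytic for $\tau_0$. So $c$ extends to an entire function, and $c_0(t,u)=c(t-\i u)$. The KMS condition reads
$c(-z)=c(z-\i\beta)$, that is, $c(-t-\i u)=c(t-\i(\beta-u))$. By \eqref{cF}, $c$ is then integrable on each horizontal line of the strip
$-\beta\le{\rm Im}\,z\le0$, and it tends to zero at both ends of the strip. Cauchy's theorem and Part (1) give
\[
\bar v'(0)=\frac12\int_0^\beta\d u\int_\rr\d t\;c(t-\i u)=\frac\beta2\int_\rr c(t)\,\d t=\beta D .
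\]
\hfill$\square$

\section{Conclusions and open problems}\label{sec:concl}

A particle of any fixed mass, weakly coupled to the surface of an ideal lattice Fermi gas, performs Brownian motion, returns to equilibrium and
obeys the Einstein relation. No parameter other than the scale of observation is sent to a limit. The gas enters the proof through the loop bound \eqref{loopdecay} and the
positivity of the golden rule rates near the diagonal. The particle enters the decoupling only through unitarity and its bounded speed.

The main open problem is a particle of fixed mass inside the gas. There $g_\lessgtr(k,t)$ does not decay at fixed $k$, and Lemma~\ref{lem:decay} fails.
Repeated collisions with the same gas particle must then be controlled through the motion of the tracer itself, which our argument does not use.
Two further questions concern the range of parameters. Our $\lambda_0$ depends on $\beta$, and at zero temperature the kinetic generator is not expected
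to have a gap, so the slowing down of the particle needs another method. At strong coupling the particle can bind fermions, and the expansion in loops no longer
converges.

\end{document}
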